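\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Rc}{\operatorname{Rc}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fe}{\mathfrak e}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{Ancient Solutions of the Ricci Flow That Do Not Split}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
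We construct ancient solutions of the Ricci flow with bounded curvature on
$(S^1\times S^3)\,\#\,k(S^2\times S^2)$ for every $k\geq1$. Their universal cover contains a line but
does not split. Thus the Cheeger--Gromoll theorem fails for ancient solutions, and in every dimension
$n\geq4$ there are closed manifolds which carry an ancient solution but no metric of nonnegative Ricci
curvature. The four-manifolds above carry no ancient solution of Type I.
\end{abstract}

\maketitle

\section{\bf Introduction}

A solution of the Ricci flow is ancient if it is defined on an interval $(-\infty,t_0]$, and it is
of Type I if $|t|\,|\Rm|$ stays bounded as $t\to-\infty$. Bakas, Kong and Ni \cite{BKN12} and Lu and
Wang \cite{LW17,LW16} found many Type I solutions on closed manifolds, namely on torus bundles over
Fano K\"ahler--Einstein manifolds and on bundles with non-abelian structural group over quaternionic
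K\"ahler manifolds. These examples raise the question of which closed manifolds carry an ancient solution.

The solutions in \cite{LW16} have positive Ricci curvature near $t=-\infty$, and in many respects
ancient solutions behave like metrics with $\Rc\geq0$. The basic structure theorem for such metrics is
that of Cheeger and Gromoll \cite{CG71}: the universal cover of a closed manifold with $\Rc\geq0$ is the
Riemannian product of a compact manifold and a Euclidean space. The same conclusion holds for closed
ancient solutions of dimension at most three, since their sectional curvature is nonnegative
\cite{Ch09}. It holds for noncollapsed closed ancient solutions in all dimensions, since by Bamler's
theorem \cite{Ba21} their fundamental group is finite. To our knowledge it also holds for every closed
example constructed so far. In this paper we show that it is false in general, even topologically. Let
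\[
N_k\doteqdot(S^1\times S^3)\,\#\,k(S^2\times S^2).
\]

\vskip .2cm
\noindent{\bf Main Theorem.} {\em For every $k\geq1$ there is an ancient solution $g(t)$,
$-\infty<t\leq-T$, of the Ricci flow on $N_k$ with the following properties.

\noindent{\rm(i)} The curvature is uniformly bounded, the scalar curvature is positive, and
$\sup|\Rc|\to0$ as $t\to-\infty$.

\noindent{\rm(ii)} As $t\to-\infty$, the spaces $(N_k,|t|^{-1}g(t))$ converge in the Gromov--Hausdorff
topology to a closed interval.

\noindent{\rm(iii)} For suitable base points, the universal cover of $(N_k,g(t))$ converges smoothly as
$t\to-\infty$ to the Ricci-flat metric of Myers, Korotkin and Nicolai.

\noindent{\rm(iv)} At every time the universal cover has two ends and contains a line, but it is not
a product with $\R$.}
\vskip .2cm

The theorem has the following consequences.

\begin{corollary}\label{cor dim}
In every dimension $n\geq4$, and in no smaller dimension, there are closed manifolds which carry an
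ancient solution but no metric with $\Rc\geq0$. For each $n\geq4$ there are infinitely many such
manifolds which also carry no shrinking or steady Ricci soliton.
\end{corollary}

\begin{corollary}\label{cor type I}
For $k\geq1$ the manifold $N_k$ carries an ancient solution, but none of Type I.
\end{corollary}

\begin{corollary}\label{cor spin}
A closed spin $4$-manifold with fundamental group $\Z$ and $b_2\geq6$ is homeomorphic to a manifold
carrying an ancient solution if and only if its signature is zero.
\end{corollary}

The construction starts from an explicit solution on $(0,\pi)\times T^3$, obtained from the shrinking
round $2$-sphere by distributing its circle factor over three circles with Kasner exponents
$(\frac23,\frac23,-\frac13)$. This solution is singular at both ends. We replace each singularity by a copy
of the periodic Schwarzschild metric of Myers \cite{My87} and Korotkin and Nicolai \cite{KN94}, in the
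Riemannian form studied in \cite{KRWY24}. The resulting family of metrics solves the Ricci flow
up to an error of size $|t|^{-1}$, and we correct it to an exact solution.

Technically, the difference from \cite{BKN12,LW17,LW16} is that the flow does not reduce to ordinary
differential equations, and there is no smooth shrinking soliton to perturb from. The Ricci-flat
metric has quadratic volume growth. Its Lichnerowicz Laplacian has a two-dimensional space of bounded
null vectors with the relevant symmetry, and these interact with the slowest modes of the shrinking sphere.
We determine this space using Weyl coordinates. We then invert the linearized flow by an energy identity of
indefinite sign, which handles the unstable modes at both scales simultaneously.

The closest earlier work is as follows. The idea of inserting Schwarzschild metrics along short circles to defeat
a fibration theorem is due to Anderson \cite{An92}, who used it for manifolds of bounded Ricci curvature.
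Brendle and Kapouleas \cite{BK17} and Deruelle and Ozuch \cite{DO24} obtained ancient solutions by
gluing ALE metrics into orbifolds, and Takahashi \cite{Ta12} found a noncompact ancient solution
emerging from the Schwarzschild metric. The Myers--Korotkin--Nicolai metric appears as a blow-up limit
of Ozuch's positive Einstein metrics \cite{Oz26}, and Firester \cite{Fi26} glued it in to produce
simply connected manifolds with pinched positive Ricci curvature.

The paper is organized as follows. In \S\ref{sec model} we describe the two model geometries and
determine the null vectors (Proposition \ref{prop kernel}). In \S\ref{sec approx} we construct the
approximate solution. In \S\ref{sec linear} we solve the linearized flow (Theorem \ref{thm linear}).
In \S\ref{sec ancient} we solve the nonlinear problem and prove the Main Theorem and its corollaries.

\section{\bf The model geometries and their linearization}\label{sec model}

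Throughout the paper $\tau\doteqdot-t$, and $c,C,\delta$ denote positive constants which may change from line to
line.

\subsection{Some facts about the Myers--Korotkin--Nicolai metric}

We use the case $n=2$ of \cite[Theorems 1 and 4, \S4.1]{KRWY24}. It provides a smooth, complete, simply
connected Ricci-flat $4$-manifold $(\tilde X,g_X)$ with an isometric $T^2$-action. The orbit space is the half
plane $\{(\rho,z):\rho\geq0\}$, and after a rescaling
\begin{equation}\label{eq weyl}
g_X=\gamma+V_1^2d\phi_1^2+V_2^2d\phi_2^2,\qquad \gamma=e^{2\alpha}(d\rho^2+dz^2),\qquad V_1V_2=\rho .
\end{equation}
The function $V_1$ vanishes on the \emph{rods} $\{\rho=0,\ |z-j|\leq\frac12\}$ with $j$ an even integer, and $V_2$
vanishes on those with $j$ odd. The endpoints of the rods are the fixed points of $T^2$, and we call them
\emph{corners}. As $\rho\to\infty$ we have, with all derivatives,
\[
\log V_i=\tfrac12\log\rho+O(e^{-\delta\rho}),\qquad
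\alpha=-\tfrac14\log\rho+\text{const}+O(e^{-\delta\rho}).
\]
The metric is invariant under the group $G$ generated by the rotations and reflections of $\phi_1$ and of
$\phi_2$, the reflection $z\mapsto-z$, and
\[
\sigma:(z,\phi_1,\phi_2)\mapsto(z+1,\phi_2,\phi_1).
\]
Let $X\doteqdot\tilde X/\la\sigma^2\ra$, so that $z$ has period $2$ on $X$. An \emph{invariant tensor} is a
$G$-invariant symmetric $2$-tensor.

Write $(y_1,y_2,y_3)=(\phi_1,\phi_2,z)$ and $p=(\frac23,\frac23,-\frac13)$, so that
$\sum p_i=\sum p_i^2=1$. If $r$ is a suitable multiple of $\rho^{3/4}$, then
\begin{equation}\label{eq kasner}
g_X=g_\infty+O(e^{-2r}),\qquad g_\infty\doteqdot dr^2+\sum_{i=1}^3c_i^2r^{2p_i}dy_i^2,\qquad c_1=c_2,
\end{equation}
with all derivatives. We modify $r$ on a compact set so that it is a smooth invariant function $r\geq1$ on $X$ and
is the above coordinate on $\{r\geq r_0\}$. We fix a cutoff function $\chi(r)$ which vanishes near
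$\{r\leq r_0\}$ and equals $1$ for $r\geq r_0+1$.

\subsection{An explicit solution with Kasner singularities}

For $0<R<\infty$ and $0<r<\pi R$ let
\[
g_R\doteqdot dr^2+\sum_{i=1}^3c_i^2\varrho^{2p_i}dy_i^2,\qquad \varrho=R\sin(r/R).
\]
We include $g_\infty$ as the case $R=\infty$, $\varrho=r$. Let $e_0=\partial_r,e_1,e_2,e_3$ be the orthonormal
frame along the coordinate directions. Put $\omega=\varrho'/\varrho$ and $K=R^{-2}$, so that
$\omega'+\omega^2=-K$. The curvature operator is diagonal in the basis $e_a\wedge e_b$, with sectional curvatures
\begin{equation}\label{eq sect}
K_{0i}=p_iK+p_i(1-p_i)\omega^2,\qquad K_{ij}=-p_ip_j\omega^2 .
\end{equation}

\begin{lemma}\label{lem model}
Let $R=\sqrt{2\tau}$ and $\theta=r/R$. In the coordinates $(\theta,y)$ the metrics $g_R$ form a solution of the
Ricci flow with scalar curvature $1/\tau$.
\end{lemma}

\begin{proof}
By \eqref{eq sect} we have $\Rc=K\operatorname{diag}(1,p_1,p_2,p_3)$. The coefficients of
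$g_R=R^2d\theta^2+\sum c_i^2(R\sin\theta)^{2p_i}dy_i^2$ have logarithmic time derivatives $-2K$ and $-2p_iK$.
\end{proof}

\subsection{The linearized operator on the end}\label{subsec end}

For any metric let
\[
Lh\doteqdot\Delta h+2\mathring{\Rm}\,h,\qquad \fq(h)\doteqdot|\nabla h|^2-2\la\mathring{\Rm}\,h,h\ra,
\]
with the sign convention $\mathring{\Rm}\,g=\Rc$. For a Ricci-flat metric, $L$ is the Lichnerowicz Laplacian.

In this subsection the metric is $g_R$, on the region $r_1\leq r\leq\pi R/2$, where $r_1\geq r_0+1$ is a large
constant. All estimates are uniform in $R$. The level set $T_r$ of $r$ is a $3$-torus of volume $c_*\varrho$,
where $c_*$ is a constant, and $\frac2\pi r\leq\varrho\leq r$.

The nonzero components of an invariant tensor in the frame $(e_a)$ are $h_{aa}$ and $h_{03}$, and they depend only on
$(r,z)$. Write $h=h^\parallel+h^\perp$, where $h^\parallel$ is obtained by averaging the components over $z$. This
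splitting is preserved by $L$, and it is orthogonal for the integrals of $|h|^2$, $|\nabla h|^2$ and $\fq$ over $T_r$. By invariance
$h^\parallel=\operatorname{diag}(h_0,h_1,h_2,h_3)$ with $h_1=h_2$. We use the orthonormal coordinates
\[
s=\frac{h_0+\sum p_ih_i}{\sqrt2},\qquad v=\frac{h_0-\sum p_ih_i}{\sqrt2},\qquad
q=\frac{h_1+h_2+4h_3}{\sqrt{18}},
\]
and we write $s(h)$, etc., when the tensor must be specified. We have
\[
|\nabla h^\parallel|^2=\sum_a h_a'^2+2\omega^2\sum_i p_i^2(h_0-h_i)^2,\qquad
\la\mathring{\Rm}\,h^\parallel,h^\parallel\ra=\sum_{a\neq b}K_{ab}h_ah_b .
\]
Substituting \eqref{eq sect} gives
\begin{equation}\label{eq q parallel}
\fq(h^\parallel)=s'^2+q'^2+v'^2+(4\omega^2+2K)v^2-2Ks^2 .
\end{equation}
Accordingly $L$ acts on $h^\parallel$ by
\begin{equation}\label{eq L parallel}
\begin{gathered}
s\mapsto s''+\omega s'+2Ks,\qquad q\mapsto q''+\omega q',\\
v\mapsto v''+\omega v'-(4\omega^2+2K)v .
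\end{gathered}
\end{equation}
The $z$-circles have length $O(r^{-1/3})$, the connection coefficients are $O(r^{-1})$, and the curvature is
$O(r^{-2})$. So for $r_1$ large the Poincar\'e inequality on these circles gives
\begin{equation}\label{eq q perp}
\int_{T_r}\fq(h^\perp)\geq\frac12\int_{T_r}\big(|\nabla h^\perp|^2+|h^\perp|^2\big).
\end{equation}

Define $\fe_h(r)\doteqdot\int_{T_r}(\fq(h)+2Ks^2)$. Since $\omega^2+K=\varrho^{-2}$, we have
$\fe_h\geq c_*\varrho\,s'^2$, and $\fe_h$ is uniformly comparable to
\[
r(s'^2+q'^2+v'^2)+\frac{v^2}r+\int_{T_r}\big(|\nabla h^\perp|^2+|h^\perp|^2\big).
\]
In particular
\begin{gather}
c\,\fe_h\leq\int_{T_r}\big(|\nabla h|^2+r^{-2}|h|^2\big)\leq C\Big(\fe_h+\frac{s^2+q^2}r\Big),\label{eq compare}\\
|s(r)-s(r_1)|^2+|q(r)-q(r_1)|^2\leq C\log\frac r{r_1}\int_{r_1}^r\fe_h\,dr .\label{eq log}
\end{gather}

\subsection{Null vectors and unstable modes of $X$}

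On $X$ we define $s,q,v$ and $\fe_h$ using $g_\infty$, while $L$ and $\fq$ now refer to $g_X$. Let $\cE$ be the
Hilbert space of invariant tensors in $H^1_{\rm loc}$ with
\[
\|h\|_\cE^2\doteqdot\|h\|^2_{H^1(r\leq r_1)}+\int_{r_1}^\infty\fe_h\,dr<\infty .
\]
Up to equivalence, this norm does not depend on $r_1$. By \eqref{eq kasner}, \eqref{eq compare} and \eqref{eq log}, the
form $\cQ_X(h)\doteqdot\int_{r_*=1}^\infty d\big(\int_{r\leq r_*}\fq(h)\big)$, that is, the integral of $\fq(h)$ over $X$ taken
along the exhaustion by $r$, is continuous on $\cE$. Hardy's inequality in the variable $\log r$ gives
$\int_{r_1}^\infty(s^2+q^2)(r\log^2r)^{-1}dr\leq C\|h\|_\cE^2$. Cutting off with functions of $\log r/\log\ell$
and letting $\ell\to\infty$, we see that smooth compactly supported tensors are dense in $\cE$. Let
\[
\cK\doteqdot\{u\in\cE:Lu=0\}.
\]

\begin{proposition}\label{prop kernel}
{\rm(i)} For $u\in\cK$ there are constants $s_\infty(u),q_\infty(u),v_2(u)$ such that, with all derivatives,
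\[
s=s_\infty+O(e^{-\delta r}),\quad q=q_\infty+O(e^{-\delta r}),\quad v=v_2r^{-2}+O(e^{-\delta r}),\quad
u^\perp=O(e^{-\delta r}).
\]
{\rm(ii)} The map $u\mapsto(s_\infty(u),q_\infty(u))$ is an isomorphism from $\cK$ onto $\R^2$.
\end{proposition}

\begin{proof}
(i) By \eqref{eq log} and local elliptic estimates on $\tilde X$, the tensor $u$ and its derivatives grow at most
polynomially. Hence the operator $L$ of $g_\infty$ maps $u$ to a tensor of size $O(e^{-r})$. The claims about $s,q,v$
follow from \eqref{eq L parallel} with $K=0$, because $u\in\cE$ excludes the homogeneous solutions $\log r$ and $r^2$.
By \eqref{eq q perp}, the average $y(r)$ of $|u^\perp|^2$ over $T_r$ satisfies $y''+y'/r\geq y-Ce^{-r/2}$.
Comparison with $Ae^{-r/2}+\epsilon e^{r/2}$, for $A$ large and $\epsilon\to0$, shows that $y=O(e^{-r/2})$. Elliptic estimates finish
the proof.

\vskip .1cm
(ii) \emph{Surjectivity.} The metric $g_X$ lies in $\cK$ and has $q_\infty\neq0$. We shall find $u_0\in\cK$ with
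$(s_\infty,q_\infty)=(1,0)$.

An invariant vector field has the form $Y=Y^0e_0+Y^3e_3$ on the end. Here $Y^3$ is odd in $z$, and
$\la\nabla_{e_1}Y,e_1\ra=\frac2{3r}Y^0$ for $g_\infty$. Using the Poincar\'e inequality on the $z$-circles and on a
compact set, we get $\int_Xr^{-2}|Y|^2\leq C\int_X|\nabla Y|^2$ for compactly supported invariant $Y$. The field
$r\partial_r=\nabla(r^2/2)$ is harmonic for $g_\infty$, so $\Delta(\chi r\partial_r)=O(e^{-r})$ on $X$. By the
Lax--Milgram lemma there is an invariant $Y_1$, with $r^{-1}Y_1$ and $\nabla Y_1$ in $L^2$, such that
$Y=\chi r\partial_r+Y_1$ is harmonic. Elliptic estimates give $\nabla^2Y_1\in L^2$. As $g_X$ is Ricci-flat,
$L(\cL_Yg_X)=\cL_{\Delta Y}g_X=0$. Since $\cL_{r\partial_r}g_\infty=2\operatorname{diag}(1,p)$, the tensor
$u_0\doteqdot\cL_Yg_X/(2\sqrt2)$ has the required properties.

\vskip .1cm
\emph{Injectivity.} Let $h\in\cK$ have $s_\infty=q_\infty=0$, so that $|h|+r|\nabla h|=O(r^{-2})$. The function $\tr h$ and
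the $1$-form $\dv h$ are harmonic and tend to zero, so they vanish. Therefore $h$ solves the linearized equation
$\Rc'(h)=0$. We will show that $h$ is pure gauge.

Every metric invariant under the rotations and reflections of $\phi_1$ and $\phi_2$ has the form
$\gamma+V_1^2d\phi_1^2+V_2^2d\phi_2^2$. For such a metric put $\rho=V_1V_2$ and
\[
\vartheta\doteqdot*_\gamma d\rho=\pm\tfrac12*d\big(\partial_{\phi_1}^\flat\wedge\partial_{\phi_2}^\flat\big).
\]
The second expression shows that $\vartheta$ is a smooth $1$-form on $\tilde X$. For $g_X$ it equals $dz$. The Ricci
tensor is given on the unit vector along $\partial_{\phi_i}$, and on the orbit space, by
\begin{equation}\label{eq ricci}
-\rho^{-1}\dv_\gamma(\rho\nabla\log V_i)\qquad\text{and}\qquad\Rc_\gamma-\sum_iV_i^{-1}\nabla^2V_i .
\end{equation}
The sum of the first expressions over $i$ is $-\rho^{-1}\Delta_\gamma\rho$.

Let a dot denote variation in the direction $h$. The functions $a_i\doteqdot\dot V_i/V_i$ are smooth on $\tilde X$,
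and $\dot\rho=\rho(a_1+a_2)$. By \eqref{eq ricci}, the smooth form $\dot\vartheta$ is closed. So $\dot\vartheta=d\dot z$ for a
smooth $T^2$-invariant function $\dot z$ on $\tilde X$, which we take to be odd in $z$. On the end
\[
|\dot\vartheta|\leq C(|h|+r|\nabla h|)|dz|,\qquad\text{so that}\qquad\partial_z\dot z=O(r^{-2}).
\]
The function $\dot z\circ\sigma-\dot z$ is constant and tends to zero. Hence $\dot z$ is odd with period $1$. It follows
that $\dot z=O(r^{-2})$ and that $\dot z$ vanishes at the corners.

Consider the invariant vector field
\[
\xi\doteqdot\frac{\frac12(a_1+a_2)\nabla\rho^2+\dot z\,\nabla z}{|\nabla z|^2},\qquad\text{for which}\quad
\xi(\rho)=\dot\rho,\quad\xi(z)=\dot z .
\]
It is smooth away from the corners, since $dz\neq0$ there, and $|\xi|=O(r^{-1})$ at infinity. In normal coordinates
$x=(x_1,x_2)\in\mathbb C^2$ at a corner, $dz=\pm\frac12d(|x_1|^2-|x_2|^2)+O(|x|^3)$, $\rho^2=O(|x|^4)$ and
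$\dot z=O(|x|^2)$. So the numerator of $\xi$ is a smooth field of size $O(|x|^3)$, and the denominator is smooth and comparable
to $|x|^2$. Hence $\xi=O(|x|)$ and $\nabla\xi=O(1)$.

The tensor $\tilde h\doteqdot h-\cL_\xi g_X$ is bounded near the corners and smooth elsewhere, and it solves
$\Rc'(\tilde h)=0$. It varies neither $\rho$ nor $*_\gamma d\rho$, so it does not vary the conformal class of $\gamma$. Thus
\[
\tilde h=2b\,\gamma+2a\,(V_1^2d\phi_1^2-V_2^2d\phi_2^2),\qquad a=a_1-\xi(\log V_1).
\]
The first expression in \eqref{eq ricci} shows that $a$ is harmonic on $X$ away from the corners. It is bounded, so the
corners are removable, and it tends to zero at infinity. Hence $a=0$. The trace-free part of the second expression in
\eqref{eq ricci} now shows that the symmetric product of $db$ and $d\rho$ has no trace-free part, so $b$ is constant. Along
the interior of a rod on which $V_1=0$, the smooth invariant tensor $\tilde h$ is a multiple of $g_X$ on the normal plane.
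This gives $b=a=0$.

Thus $h=\cL_\xi g_X$ away from the corners, and there $\Delta\xi=\dv h-\frac12\nabla\tr h=0$. The function $|\xi|^2$ is
therefore subharmonic, and it tends to zero at the corners and at infinity. So $\xi=0$ and $h=0$.
\end{proof}

\begin{lemma}\label{lem unstable}
On invariant $L^2$ tensors, $L$ has finitely many positive eigenvalues $\lambda_1,\dots,\lambda_m$, counted with
multiplicity, and no other positive spectrum. The orthonormal eigentensors $\psi_j$ decay exponentially with all derivatives, and they are orthogonal to
$\cK$. If $h\in\cE$ is orthogonal to all $\psi_j$ and $\cQ_X(h)\leq0$, then $h\in\cK$.
\end{lemma}

\begin{proof}
Let $r_1$ be large and let $s(r_1)=q(r_1)=0$. By \eqref{eq kasner}, \eqref{eq compare} and \eqref{eq log}, the end
contributes at least $\frac12\int\fe_h\,dr$ to $\cQ_X(h)$. The contribution of $\{r\leq r_1\}$ is nonnegative on a subspace of
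finite codimension, by Rellich's theorem. This proves the first assertion. Exponential decay follows from
$\Delta|\psi_j|\geq(\lambda_j-Cr^{-2})|\psi_j|$, and orthogonality to $\cK$ follows by integration by parts.

By the spectral theorem, $\cQ_X(h)+\sum\lambda_j\la h,\psi_j\ra^2\geq0$ for compactly supported $h$, and hence for all
$h\in\cE$. A tensor as in the last assertion minimizes this form, so it satisfies $Lh=0$.
\end{proof}

From now on $r_1$ is fixed, and is so large that $u\mapsto(s(r_1),q(r_1))$ is an isomorphism from $\cK$ onto $\R^2$. We fix a
norm $|u|$ on $\cK$, and $u_0\in\cK$ is the element with $(s_\infty,q_\infty)=(1,0)$.

\section{\bf The approximate solution}\label{sec approx}

\subsection{The closed manifold}

Let $R=\sqrt{2\tau}$ with $\tau$ large. Take two copies of $\{r<(\pi-1)R\}\subset X$, and glue them over $\{r>R\}$ by
\begin{equation}\label{eq glue}
(r,z,\phi_1,\phi_2)\mapsto(\pi R-r,\,z,\,\phi_2,\,\phi_1).
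\end{equation}
This map is an isometry of $g_R$. The result is a closed manifold $M_t$. The action of $G$ on the first copy extends to $M_t$,
and there is an involution $\varepsilon$ which exchanges the two copies. A tensor on $M_t$ is called \emph{invariant} if it is
invariant under $G$ and $\varepsilon$.

The vector field
\[
\mathbf t\doteqdot\partial_t-\chi(r)\frac r{2\tau}\,\partial_r
\]
equals the time derivative at fixed $(\theta,y)$ where $\chi=1$. So it is a well-defined invariant vector field on
$\bigcup_tM_t\times\{t\}$. We use its flow to identify all $M_t$ with one manifold $M$. From now on $\partial_t$ denotes the Lie
derivative along $\mathbf t$. Let $\tilde M$ be the cover of $M$ on which $z$ is real valued.

An invariant tensor is determined by its restriction to the half $\{r\leq\pi R/2\}$ of the first copy. All estimates and integrals are taken over this
half. No boundary terms arise when we integrate by parts, since an integral over $M$ is twice the integral over
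the half. Note that $1\leq r\leq C\sqrt\tau$.

Let $u$ be an element of $\cK$ or one of the $\psi_j$. In the first case let $u_\infty$ be the tensor on the end with constant
components $(s,q,v)=(s_\infty,q_\infty,0)$, and in the second case let $u_\infty=0$. Fix a cutoff function $\zeta$ with $\zeta=1$
on $[0,\frac12]$ and $\zeta=0$ on $[1,\infty)$. We define an invariant tensor $u^t$ on $M_t$ as follows. On $\{r\leq r_0\}$ it
equals $u$. On $\{r\geq r_0\}$ we take the components of
\[
u_\infty+\zeta(r/R)(u-u_\infty)
\]
in the frame of $g_\infty$, and use them as the components of $u^t$ in the corresponding frame of
$dr^2+\sum c_i^2\big((1-\chi)r+\chi\varrho\big)^{2p_i}dy_i^2$. Our approximate solution is
\[
\bar g(t)\doteqdot(g_X)^t .
\]
It equals $g_R$ for $r\geq R$, it is $g_R+O(e^{-2r})$ for $r\geq r_0+1$, and it converges to $g_X$ on compact subsets of $X$ as
$t\to-\infty$.

\subsection{Error estimates}

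Norms, covariant derivatives, $L$ and $\fq$ now refer to $\bar g(t)$. We write $\la\cdot,\cdot\ra$ and $\|\cdot\|$ for the
$L^2$ product and norm, and we put
\[
N(h)^2\doteqdot\|\nabla h\|^2+\|r^{-1}h\|^2 .
\]
Then $\tau^{-1}\|h\|^2\leq CN(h)^2$. Since $\int r^{-2}d\mu\leq C\log\tau$, we also have
\begin{equation}\label{eq L1}
\int r^{-2}|h|\,d\mu\leq C\sqrt{\log\tau}\,N(h).
\end{equation}
Let $E\doteqdot\partial_t\bar g+2\Rc(\bar g)$, define $\nu$ by $\partial_td\mu=\nu\,d\mu$, and let
\[
D_th\doteqdot\partial_th-\tfrac12\big(\partial_t\bar g\circ h+h\circ\partial_t\bar g\big).
\]
With this definition $\frac d{dt}\la h,\tilde h\ra=\la D_th,\tilde h\ra+\la h,D_t\tilde h\ra+\la\nu h,\tilde h\ra$.

\begin{lemma}\label{lem approx}
For large $\tau$, all $l\geq0$ and all $u\in\cK$ the following hold.

\noindent{\rm(i)} $|\nabla^l\Rm|\leq C_lr^{-2}$, $|\nabla^l\partial_t\bar g|\leq C_l\tau^{-1}$,
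$|\nabla^lE|\leq C_l\tau^{-1}e^{-r}$, and $\nu=-\tau^{-1}+O(\tau^{-1}e^{-r})$.

\noindent{\rm(ii)} $Lu^t=\tau^{-1}s_\infty(u)\,u_0^t+O(\tau^{-1}r^{-2})|u|$ and
$L\psi_j^t=\lambda_j\psi_j^t+O(\tau^{-1}r^{-2})$. Moreover $D_tu^t=O(\tau^{-1}r^{-2})|u|$ and
$D_t\psi_j^t=O(\tau^{-1}r^{-2})$.

\noindent{\rm(iii)} $\la\psi_i^t,\psi_j^t\ra=\delta_{ij}+O(\tau^{-1})$, $\la u^t,\psi_j^t\ra=O(\tau^{-1})|u|$,
$\|u^t\|^2\geq c\tau|u|^2$, and $N(u^t)^2\leq C\log\tau\,|u|^2$.

\noindent{\rm(iv)} Every invariant tensor satisfies $|\nabla^lh|\leq C_lr^{-1/2}\|h\|_{H^{l+3}}$.
\end{lemma}

\begin{proof}
On $\{r\leq r_0+1\}$ the tensors $\bar g-g_X$, $u^t-u$, $\psi_j^t-\psi_j$ and their time derivatives are $O(\tau^{-1})$ with
all derivatives. This gives (i) and (ii) there. Elsewhere we compute with components in the frame of $g_R$. The structure
of this frame differs from the case $R=\infty$ through
\begin{equation}\label{eq small}
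\begin{gathered}
\varrho/r-1=O(r^2/\tau),\quad\omega-r^{-1}=O(r/\tau),\\
K=O(1/\tau),\quad\mathbf t(r)=O(r/\tau).
\end{gathered}
\end{equation}

(i) The first two bounds follow from \eqref{eq sect} and Lemma \ref{lem model}. For $r\leq R/2$, the tensor $E$ is a smooth
function of the quantities in \eqref{eq small} and of the $2$-jet of the components of $g_X-g_\infty$. It vanishes when these
components are set to zero, by Lemma \ref{lem model}. It also vanishes when the quantities in \eqref{eq small} are set to zero,
because $g_X$ is Ricci-flat. So it is bounded by $\tau^{-1}e^{-2r}$ times a power of $r$. For $r\geq R/2$ it is bounded by $e^{-2r}$ times a power
of $r$, and this is $O(\tau^{-1}e^{-r})$. The derivatives of $E$, and $\nu+\tau^{-1}$, are treated in the same way.

(ii) For the flow $g_R$, a tensor with constant components is annihilated by $D_t$. By \eqref{eq L parallel}, the operator $L$ of
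$g_R$ maps $u_\infty$ to $\tau^{-1}s_\infty(u)(u_0)_\infty$. By Proposition \ref{prop kernel}, the difference $u-u_\infty$ consists
of the $z$-independent term $v_2r^{-2}$ and an exponentially small term. By \eqref{eq small}, passing from $g_\infty$ to $g_R$
changes $L(u-u_\infty)$ by $O(\tau^{-1}r^{-2})|u|$. Its time derivative and the terms produced by $\zeta$, which are $O(R^{-4})|u|$, obey the same bound.
The terms containing $g_X-g_\infty$ change by $O(\tau^{-1}e^{-r})|u|$, as in (i). Since $Lu=0$ on $X$, the claims for $u$ follow.
The same argument applies to $\psi_j$.

(iii) This follows from \eqref{eq small}, Lemma \ref{lem unstable} and Proposition \ref{prop kernel}. The lower bound for
$\|u^t\|$ uses the injectivity in Proposition \ref{prop kernel}(ii).

(iv) The cover $\tilde M$ has uniformly bounded geometry, so the Sobolev inequality holds on its unit balls. Such a ball has width
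$O(r^{1/3})$ in $z$ and $O(r^{-2/3})$ in each $\phi_i$. Hence the integral over the ball of a nonnegative invariant function is at
most $Cr^{-1}$ times its integral over $M$.
\end{proof}

\section{\bf The linearized flow}\label{sec linear}

\subsection{A lower bound for the energy}

Let $\cQ_t(h)\doteqdot\int\fq(h)\,d\mu=-\la Lh,h\ra$. For $r\geq r_1$ we define $s,q,v$ and $\fe_h$ using $g_R$, and we put
\[
\|h\|_\cE^2\doteqdot\|h\|^2_{H^1(r\leq r_1)}+\int_{r_1}^{\pi R/2}\fe_h\,dr,\qquad
\tilde\cQ_t(h)\doteqdot\cQ_t(h)+\frac{c_*}\tau\int_{r_1}^{\pi R/2}s^2\varrho\,dr .
\]
We use the same symbols for the associated bilinear forms. Call an invariant tensor $\eta$ \emph{normalized} if
$s(r_1)=q(r_1)=0$. For such $\eta$, \eqref{eq compare} and \eqref{eq log} give
\begin{equation}\label{eq hardy}
N(\eta)^2\leq C\log^2\tau\,\|\eta\|_\cE^2,\qquad\|\eta\|^2\leq C\tau\log\tau\,\|\eta\|_\cE^2,
\end{equation}
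and, for $r_3\geq r_1$,
\begin{equation}\label{eq tail}
\int_{r\geq r_3}e^{-r}\big(|\nabla\eta|^2+|\eta|^2\big)\leq Ce^{-r_3/2}\|\eta\|_\cE^2 .
\end{equation}

\begin{lemma}\label{lem coercive}
There are constants $r_2>r_1$, $c$ and $C$ such that, for large $\tau$ and all normalized $\eta$,
\[
\tilde\cQ_t(\eta)+C\sum_j\la\eta,\psi_j^t\ra^2\geq c\|\eta\|_\cE^2+\frac12\int_{r_2}^{\pi R/2}\fe_\eta\,dr .
\]
\end{lemma}

\begin{proof}
Otherwise, for each large integer $i$ the inequality fails with $r_2=C=i$ and $c=1/i$, at some time $t_i\leq-i^2$, for a normalized
$\eta_i$ with $\|\eta_i\|_\cE=1$. Fix $r_3>r_1$. Since $\bar g=g_R+O(e^{-2r})$ and $2K=1/\tau$, it follows from \eqref{eq tail}
that for $i\geq r_3$
\begin{equation}\label{eq contra}
\int_{r\leq r_3}\fq(\eta_i)+\frac12\int_{r_3}^{\pi R/2}\fe_{\eta_i}\,dr+i\sum_j\la\eta_i,\psi_j^{t_i}\ra^2
\leq Ce^{-r_3/2}+\frac1i ,
\end{equation}
where $C$ is independent of $i$ and $r_3$. A subsequence of $\eta_i$ converges weakly in $H^1_{\rm loc}(X)$ to a normalized
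$\eta\in\cE$. The first term in \eqref{eq contra} is bounded below as $i\to\infty$. So by \eqref{eq log} and the exponential
decay of $\psi_j$ we have $\la\eta,\psi_j\ra=0$ for all $j$. Letting $i\to\infty$ and then $r_3\to\infty$ gives $\cQ_X(\eta)\leq0$.
By Lemma \ref{lem unstable}, $\eta\in\cK$. As $\eta$ is normalized, $\eta=0$.

By Rellich's theorem, $\eta_i\to0$ in $L^2(r\leq r_3)$. So \eqref{eq contra} and the first inequality in \eqref{eq compare} give
$\limsup\|\eta_i\|_\cE^2\leq Ce^{-r_3/2}$. For large $r_3$ this is a contradiction.
\end{proof}

Let $U_t$ be the span of $u_0^t,\psi_1^t,\dots,\psi_m^t$. The tensors $\psi_j^t$ are the unstable modes of the Ricci-flat metric,
and $u_0^t$ represents the change of scale of the shrinking sphere.

\begin{proposition}\label{prop gap}
If $\tau$ is large and the invariant tensor $h$ is $L^2$-orthogonal to $U_t$, then
\[
\cQ_t(h)+\frac1{2\tau}\|h\|^2\geq\frac c{\log^2\tau}\,N(h)^2 .
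\]
\end{proposition}

\begin{proof}
Write $h=u^t+\eta$ with $u\in\cK$ and $\eta$ normalized. The trace inequality at $r=r_1$ gives $|u|\leq CN(h)$, and so
$N(\eta)\leq C\sqrt{\log\tau}\,N(h)$. By Lemma \ref{lem approx}(ii) and \eqref{eq L1}, for any invariant $f$
\[
|\tilde\cQ_t(u^t,f)|\leq C\tau^{-1}\sqrt{\log\tau}\,|u|\,N(f),
\]
because the leading term of $-\la Lu^t,f\ra$ is cancelled by the second term of $\tilde\cQ_t$. We have
$\tilde\cQ_t(h)=\tilde\cQ_t(\eta)+\tilde\cQ_t(u^t,h+\eta)$, and $\la\eta,\psi_j^t\ra=-\la u^t,\psi_j^t\ra=O(\tau^{-1})|u|$.
So Lemma \ref{lem coercive} yields
\begin{equation}\label{eq step1}
\tilde\cQ_t(h)\geq c\|\eta\|_\cE^2+\frac12\int_{r_2}^{\pi R/2}\fe_\eta\,dr-C\frac{\log\tau}\tau N(h)^2 .
\end{equation}

Next we estimate $\tilde\cQ_t(h)-\cQ_t(h)$. Put $\hat s\doteqdot s_\infty(u)+s(\eta)$, so that $s(h)=\hat s+O(r^{-2})|u|$. The
condition $\la h,u_0^t\ra=0$ and \eqref{eq L1} imply
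\[
\Big|\int_{r_2}^{\pi R/2}\hat s\,\varrho\,dr\Big|\leq C\log\tau\,N(h).
\]
Extend $\hat s$ by a constant to $[0,r_2]$, and then by reflection across the equator to the round $2$-sphere of radius $R$. The
first nonzero eigenvalue on rotationally symmetric functions which are even across the equator is $6/R^2=3/\tau$. Since
$\int_{r_2}^{\pi R/2}\varrho\,dr\geq c\tau$, we get
\[
\int_{r_2}^{\pi R/2}\hat s^2\varrho\,dr\leq\frac\tau3\int_{r_2}^{\pi R/2}s(\eta)'^2\varrho\,dr+C\frac{\log^2\tau}\tau N(h)^2 .
\]
Using $s(h)^2\leq\frac32\hat s^2+Cr^{-4}|u|^2$ on $[r_2,\pi R/2]$, and $\fe_\eta\geq c_*\varrho\,s(\eta)'^2$, we obtain
\[
\frac{c_*}\tau\int_{r_1}^{\pi R/2}s(h)^2\varrho\,dr\leq\frac12\int_{r_2}^{\pi R/2}\fe_\eta\,dr+\frac C\tau N(h)^2 .
\]
Together with \eqref{eq step1} this gives
\begin{equation}\label{eq step2}
\cQ_t(h)\geq c\|\eta\|_\cE^2-C\frac{\log\tau}\tau N(h)^2 .
\end{equation}

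Finally, by Lemma \ref{lem approx}(iii) and \eqref{eq hardy},
\[
|u|^2\leq C\tau^{-1}\|u^t\|^2\leq C\big(\tau^{-1}\|h\|^2+\log\tau\,\|\eta\|_\cE^2\big).
\]
Hence $N(h)^2\leq2N(u^t)^2+2N(\eta)^2\leq C\log^2\tau\,(\|\eta\|_\cE^2+\tau^{-1}\|h\|^2)$. The proposition follows from this and
\eqref{eq step2}.
\end{proof}

\subsection{A right inverse}

For $T$ large, let $\cX$ and $\cY$ be the Banach spaces of invariant tensors on $M\times(-\infty,-T]$ with the norms
\begin{align*}
\|h\|_\cX^2&\doteqdot\sup_t\,\tau^{4/5}\|h\|_{H^7}^2+\int\tau^{4/5}\big(\|r^{-1}h\|^2+\|\nabla h\|_{H^7}^2\big)\,dt,\\
\|f\|_\cY^2&\doteqdot\int\tau^{9/10}\big(\|rf\|^2+\|f\|_{H^6}^2\big)\,dt .
\end{align*}

\begin{theorem}\label{thm linear}
For all large $T$ there is a linear map $\mathcal G:\cY\to\cX$, with norm bounded independently of $T$, such that
$(D_t-L)\mathcal Gf=f$.
\end{theorem}

\begin{proof}
\emph{Step 1: an energy inequality.} Let $a=\frac{17}{20}$. Let $h$ be smooth and invariant, with compact support in
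$M\times(-\infty,-T)$. Write $h=h_++h_-$, where
\[
h_+=b_0u_0^t+\sum_jb_j\psi_j^t\in U_t,\qquad h_-\perp U_t .
\]
The tensors $u_0,\psi_1,\dots,\psi_m$ are linearly independent on a fixed compact subset of $X$. So
$c|b|^2\leq N(h_+)^2\leq C\log\tau\,|b|^2$. We \textbf{claim} that
\begin{equation}\label{eq main}
\int\tau^a\la D_th-Lh,\,h_--h_+\ra\,dt\geq c\,I,\qquad
I\doteqdot\int\frac{\tau^a}{\log^2\tau}\big(N(h_+)^2+N(h_-)^2\big)\,dt .
\end{equation}

Since $L$ is symmetric, $\la-Lh,h_--h_+\ra=\cQ_t(h_-)-\cQ_t(h_+)$. Differentiating $\la h_+,h_-\ra=0$ shows that the mixed terms in
$\la D_th,h_--h_+\ra$ are
\[
\la D_th_+,h_-\ra-\la D_th_-,h_+\ra=2\la D_th_+,h_-\ra+\la(\nu+\tau^{-1})h_+,h_-\ra .
\]
The derivatives of the coefficients $b_j$ do not contribute, because $h_-\perp U_t$. So by Lemma \ref{lem approx} and
\eqref{eq L1} the mixed terms are $O(\tau^{-1}\sqrt{\log\tau})N(h_+)N(h_-)$. Also
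\[
\la D_th_\pm,h_\pm\ra=\frac12\frac d{dt}\|h_\pm\|^2+\frac1{2\tau}\|h_\pm\|^2+O(\tau^{-1})N(h_\pm)^2 .
\]
We integrate by parts in $t$. Up to an error which is $o(1)I$ as $T\to\infty$, the left side of \eqref{eq main} equals
\[
\int\tau^a\Big(\cQ_t(h_-)+\frac{1+a}{2\tau}\|h_-\|^2\Big)dt
+\int\tau^a\Big(\la Lh_+,h_+\ra-\frac{1+a}{2\tau}\|h_+\|^2\Big)dt .
\]
The first bracket is at least $c(\log\tau)^{-2}N(h_-)^2$ by Proposition \ref{prop gap}. By Lemma \ref{lem approx}(ii) and (iii), the
second bracket equals
\[
\frac{1-a}{2\tau}\|u_0^t\|^2b_0^2+\sum_j\lambda_jb_j^2+O\Big(\frac{\log\tau}\tau\Big)|b|^2
\ \geq\ c|b|^2\ \geq\ \frac c{\log\tau}N(h_+)^2 .
\]
This proves the claim.

\vskip .1cm
\emph{Step 2: weak solutions.} We use the duality argument of Lions \cite{Li61}. Let $H$ be the Hilbert space of invariant tensors with
$\|h\|_H^2\doteqdot\int\tau^a(\log\tau)^{-2}N(h)^2dt<\infty$. For a smooth invariant $\varphi$ with compact support in
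$M\times(-\infty,-T)$, define $A\varphi\in H$ by
\[
(h,A\varphi)_H=\int\la h,-D_t\varphi-\nu\varphi-L\varphi\ra\,dt\qquad\text{for all }h\in H,
\]
and put $[\varphi]^2\doteqdot\int\tau^{-a}(\log\tau)^{-2}N(\varphi)^2dt$. Apply \eqref{eq main} to
$h=\tau^{-a}(\varphi_--\varphi_+)$, for which $\varphi=\tau^a(h_--h_+)$. It gives $(h,A\varphi)_H\geq cI$. Since $\|h\|_H^2$ and
$[\varphi]^2$ are both at most $2I$, we conclude that $\|A\varphi\|_H\geq c[\varphi]$. For $f\in\cY$ we have
\[
\Big|\int\la f,\varphi\ra\,dt\Big|\leq\Big(\int\tau^a\log^2\tau\,\|rf\|^2dt\Big)^{1/2}[\varphi]\leq C\|f\|_\cY\|A\varphi\|_H .
\]
So there is a unique $h=\mathcal Gf$ in the closure of the range of $A$ with $(h,A\varphi)_H=\int\la f,\varphi\ra dt$ for all $\varphi$.
It depends linearly on $f$. By averaging test tensors over the symmetry group, we see that it is a weak solution of $D_th-Lh=f$. Moreover
\begin{equation}\label{eq weak}
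\int\tau^{4/5}N(h)^2dt\leq C\|h\|_H^2\leq C\|f\|_\cY^2 .
\end{equation}

\vskip .1cm
\emph{Step 3: derivatives.} By parabolic regularity on the closed manifold $M$, the solution lies in $L^2H^8\cap C^0H^7$ on compact
time intervals. By Lemma \ref{lem approx}(i) and $\tau^{-1}\leq Cr^{-2}$,
\[
D_t\nabla^lh=\Delta\nabla^lh+\sum_{i=0}^lA_{i,l}*\nabla^ih+\nabla^lf,\qquad|A_{i,l}|\leq Cr^{-2}.
\]
Hence $\frac d{dt}\|h\|^2\leq C\|r^{-1}h\|^2+\|rf\|^2$, and for $1\leq l\leq7$
\[
\frac d{dt}\|\nabla^lh\|^2+\|\nabla^{l+1}h\|^2\leq C\Big(\|r^{-1}h\|^2+\sum_{i=1}^l\|\nabla^ih\|^2+\|\nabla^{l-1}f\|^2\Big).
\]
Multiply these inequalities by $\tau^{4/5}$, which is decreasing in $t$. By \eqref{eq weak} we have $\int\tau^{-1/5}\|h\|^2dt<\infty$,
so $\tau^{4/5}\|h\|^2\to0$ along a sequence of times tending to $-\infty$. Likewise $\tau^{4/5}\|\nabla^lh\|^2\to0$ along a sequence
as soon as it is known to be integrable. Integrating from such times, starting from \eqref{eq weak} and using induction on $l$, we
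obtain $\|h\|_\cX\leq C\|f\|_\cY$.
\end{proof}

\section{\bf Ancient solutions on $N_k$}\label{sec ancient}

\subsection{Existence of ancient solutions on $M$}

We look for a solution $g=\bar g+h$ of the Ricci--DeTurck flow
\[
\partial_tg=-2\Rc(g)+\cL_Wg,\qquad W^l=g^{ij}\big(\Gamma_{ij}^l(g)-\Gamma_{ij}^l(\bar g)\big).
\]
The linearization of the right side at $\bar g$ is the Lichnerowicz Laplacian $Lh-\Rc\circ h-h\circ\Rc$. Substituting
$2\Rc(\bar g)=E-\partial_t\bar g$, we can write the equation as
\begin{equation}\label{eq nonlinear}
D_th-Lh=-E+Q(h),
\end{equation}
where, by the standard formula in \cite{Sh89},
\[
Q(h)=F_1(h)*h*\nabla^2h+F_2(h)*\nabla h*\nabla h+F_3(h)*\Rm*h*h+E*h .
\]
Here the $F_i$ are smooth functions of $h$ on $\{|h|\leq\frac12\}$.

\begin{theorem}\label{thm existence}
For $T$ large, \eqref{eq nonlinear} has a smooth invariant solution on $M\times(-\infty,-T]$ with $|\nabla^lh|\leq C\tau^{-2/5}$ for
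$0\leq l\leq4$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem approx}(i), $\|E\|_\cY^2\leq C\int\tau^{9/10-2}dt\leq CT^{-1/10}$. Let $h$ and $\tilde h$ lie in the unit ball of
$\cX$. By Lemma \ref{lem approx}(iv),
\begin{equation}\label{eq sup}
|\nabla^lh|\leq Cr^{-1/2}\|h\|_{H^7}\leq Cr^{-1/2}\tau^{-2/5}\qquad(0\leq l\leq4).
\end{equation}
Put $P(h)\doteqdot\|r^{-1}h\|+\|\nabla h\|_{H^7}$. Each term of $\nabla^lQ(h)$ with $l\leq6$ is a product of derivatives of $h$ of total
order at most $8$. All factors except one of highest order are controlled by \eqref{eq sup}. The remaining factor either carries a derivative,
or is multiplied by a coefficient of size $O(r^{-2})$. In $rQ(h)$ the extra factor $r$ costs only $r^{1/2}\leq C\tau^{1/4}$, by
\eqref{eq sup}. The same applies to differences, so
\begin{align*}
\|r(Q(h)-Q(\tilde h))\|&+\|Q(h)-Q(\tilde h)\|_{H^6}\\
&\leq C\tau^{1/4}\Big(\tau^{-2/5}P(h-\tilde h)+\|h-\tilde h\|_{H^7}\big(P(h)+P(\tilde h)\big)\Big).
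\end{align*}
Since $\frac9{10}+\frac12-\frac45=\frac45-\frac15$, this gives
$\|Q(h)-Q(\tilde h)\|_\cY\leq CT^{-1/10}\|h-\tilde h\|_\cX$. So for large $T$ the map $h\mapsto\mathcal G(-E+Q(h))$ is a contraction of
the unit ball of $\cX$ into itself. Its fixed point solves \eqref{eq nonlinear} and satisfies \eqref{eq sup}. It is smooth by the
regularity theory of strictly parabolic quasilinear systems.
\end{proof}

Let $\Phi_t$, $t\leq-T$, be the diffeomorphisms generated by $-W$, with $\Phi_{-T}=\operatorname{id}$. They exist for all such $t$ since $M$
is closed. Then
\[
g(t)\doteqdot\Phi_t^*(\bar g(t)+h(t))
\]
is an ancient solution of the Ricci flow on $M$. Its lift to $\tilde M$ is invariant under $G$ and $\varepsilon$.

\subsection{The topology of the quotients}

For even $k$ let $\beta_k\doteqdot\sigma^k$. For odd $k$ let $\beta_k$ be $\varepsilon\sigma^k$ followed by the reflection of $\phi_1$. By
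\eqref{eq glue}, in the coordinates $(\theta,z,\phi_1,\phi_2)$ of the first copy these maps are
\[
(\theta,z+k,\phi_1,\phi_2)\qquad\text{and}\qquad(\pi-\theta,z+k,-\phi_1,\phi_2),
\]
respectively. The group $\la\beta_k\ra$ acts freely, properly and cocompactly on $\tilde M$, and it preserves $g(t)$.

\begin{lemma}\label{lem topology}
$\tilde M/\la\beta_k\ra$ is diffeomorphic to $N_k$.
\end{lemma}

\begin{proof}
The circle action by rotations of $\phi_2$ commutes with $\beta_k$. It is free outside its fixed set, which consists of the $2$-spheres over the odd
rods of the first copy and over the even rods of the second. The closure $\tilde Z$ of $\{\phi_2=0\}$ is a cross-section for this action,
and its boundary is the fixed set. It is diffeomorphic to $S^2\times\R$ with one open ball removed at each integer height, alternately at the
north and the south pole. The map $\beta_k$ acts on it by a rotation of $S^2$ together with the translation by $k$. So
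$Z\doteqdot\tilde Z/\la\beta_k\ra$ is $S^2\times S^1$ with $k$ open balls removed, and
\[
\tilde M/\la\beta_k\ra=(Z\times S^1)\cup(\partial Z\times D^2)=\partial(Z\times D^2).
\]
The manifold $Z$ is obtained from a solid torus by attaching $k$ $2$-handles along curves which are null-homotopic in the solid torus. So
$Z\times D^2$ is obtained from $S^1\times D^4$ by attaching $k$ $2$-handles along null-homotopic circles in $S^1\times S^3$. In a
$4$-manifold such circles form an unlink. The framings are the untwisted ones, because $Z$ is parallelizable. Hence $Z\times D^2$ is the
boundary connected sum of $S^1\times D^4$ and $k$ copies of $S^2\times D^3$, and its boundary is $N_k$.
\end{proof}

In particular $\tilde M$ is the universal cover of each $N_k$. It has two ends, and $H_2(\tilde M;\Z)$ has infinite rank.

\subsection{Proof of the Main Theorem}

By Lemma \ref{lem topology}, $g(t)$ descends to an ancient solution on $N_k$. At each time it is isometric to $\bar g+h$.

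(i) By Lemma \ref{lem approx}(i) and Theorem \ref{thm existence}, the curvature is bounded and $|\Rc|\leq C\tau^{-2/5}$. A closed ancient
solution has nonnegative scalar curvature. Ours is not static, since its volume is comparable to $\tau$. So the scalar curvature is
positive by the strong maximum principle.

(ii) For $\bar g(t)$, the set $\{r\leq r_1\}$ has bounded diameter and the tori $T_r$ have diameter $O(\tau^{1/3})$. So $\tau^{-1}\bar g(t)$
collapses to the interval $([0,\pi],2\,d\theta^2)$ for even $k$, and to its quotient by the reflection for odd $k$. The same holds for
$\bar g+h$, as $h\to0$ uniformly.

(iii) With base points in $\{r\leq r_0\}$, the metrics $\bar g+h$ on $\tilde M$ converge in $C^4_{\rm loc}$ to $(\tilde X,g_X)$. By Shi's
derivative estimates \cite{Sh89}, the convergence is smooth in the Cheeger--Gromov sense.

(iv) A complete manifold with two ends contains a line. If $\tilde M$ were a product $Y\times\R$, then $Y$ would be compact, because $\tilde M$ has
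two ends. This is impossible, since $H_2(\tilde M;\Z)$ has infinite rank. \qed

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor dim}]
For $n\geq4$ take the product of $g(t)$ with a static flat torus $T^{n-4}$. The manifolds $N_k\times T^{n-4}$ have distinct second Betti numbers.
Their universal cover has second homology of infinite rank, so by \cite{CG71} they carry no metric with $\Rc\geq0$. They carry no steady soliton, since closed steady
solitons are Ricci-flat. They carry no shrinking soliton, since closed shrinking solitons have finite fundamental group. For $n\leq3$, a closed
ancient solution has nonnegative sectional curvature \cite{Ch09}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor type I}]
Suppose that $\hat g(t)$, $t\leq-1$, is a solution on $N_k$ with $|\Rm|\leq C/\tau$. The distance distortion estimate \cite[Lemma 8.3]{Pe02} gives
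$\frac d{dt}\operatorname{dist}\geq-C\tau^{-1/2}$, so $\operatorname{diam}\hat g(t)\leq C\sqrt\tau$. Thus the metrics $\tau^{-1}\hat g(t)$ have
bounded curvature and bounded diameter. The Euler characteristic of $N_k$ is $2k\neq0$, so their volume is bounded below by the
Chern--Gauss--Bonnet formula. They therefore satisfy a uniform Sobolev inequality, and Perelman's entropy $\mu(\hat g(-\tau),\tau)$ is bounded below.
By \cite[Theorem 1.1]{Ba21}, a closed ancient solution with this property has finite fundamental group. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor spin}]
An ancient solution on such a manifold has nonnegative scalar curvature. It cannot be Ricci-flat, because by \cite{CG71} a closed Ricci-flat
manifold with infinite fundamental group has zero Euler characteristic, whereas here the Euler characteristic is $b_2>0$. So the scalar curvature is
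positive at some time, and the signature vanishes by Lichnerowicz's theorem.

Conversely, suppose that the signature is zero. Hambleton and Teichner \cite{HT97} proved that a closed oriented $4$-manifold with fundamental
group $\Z$ and $b_2-|\text{signature}|\geq6$ is homeomorphic to the connected sum of $S^1\times S^3$ and a simply connected manifold. In our case the
intersection form of the latter is even and has signature zero. By Freedman's classification \cite{Fr82}, the given manifold is homeomorphic to $N_k$
with $2k=b_2$, and the Main Theorem applies.
\end{proof}

\end{document}
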